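\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper,margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\f}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title{Nonnegatively curved Riemannian foliations without deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the basic Betti numbers of a complete Riemannian foliation are bounded in terms of its codimension, a lower bound for its transverse sectional curvature and the diameter of its space of leaf closures. This answers a question of Caramello and T\"oben. We also obtain sharp bounds for the structural algebra of a nonnegatively curved Killing foliation of codimension $q$ with vanishing first basic Betti number. Its dimension is at most $2q/3$, and at most $q/3$ if its fields have constant length. The second bound is an obstruction to nonnegatively curved connection metrics on torus bundles.
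\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Killing foliation of a compact manifold can be deformed into a foliation with closed leaves. F.~Caramello and D.~T\"oben showed in \cite{CT1} that this can be done while keeping the transverse curvature positive, and used it to transfer theorems from orbifolds to foliations. The method has two limitations. Basic Betti numbers may jump under the deformation, and the condition $\sec_\f\geq0$ is not open. Here we treat questions on which these limitations matter by working with the foliation itself.

M.~Gromov bounded the Betti numbers of a manifold in terms of its dimension, its diameter and a lower curvature bound \cite{G}. A transverse version for positively curved Killing foliations appears in \cite[Theorem E]{CT2}, under the assumption that the structural algebra acts in an equivariantly formal way. It is asked there whether that assumption can be dropped. We show that it can, and that the foliation need not be Killing.

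\begin{thmx}\label{A}
There is a constant $C(q,D)$ with the following property. If $\f$ is a complete Riemannian foliation of codimension $q$ of a connected manifold $M$, with $\sec_\f\geq-1$ and $\operatorname{diam}(M/\overline\f)\leq D$, then
$$\sum_i b^i_B(\f)\leq C(q,D).$$
In particular, if $\sec_\f\geq0$ and $M/\overline\f$ is compact, the sum is bounded by a constant depending only on $q$.
\end{thmx}

The proof follows Gromov's scheme, as presented by J.~Cheeger \cite{C}. The known bound for Alexandrov spaces \cite{Ko} does not apply directly, because basic cohomology is not the cohomology of $M/\overline\f$. Small balls are not acyclic for it, and there is no uniform scale at which they become tubes.

Recall that the \emph{defect} of a Killing foliation is $d=\dim\overline\f-\dim\f$, the dimension of its structural algebra. In positive curvature $d\leq\lfloor(q+1)/2\rfloor$, by \cite[Theorem A]{CT1}. The following is the counterpart in nonnegative curvature.

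\begin{thmx}\label{B}
Let $\f$ be a Riemannian foliation of codimension $q$ of a compact connected manifold, with $\sec_\f\geq0$. Let $\fa$ be an Abelian algebra of transverse Killing vector fields and $\fp\subset\fa$ the subspace of parallel ones. Then
$$\dim(\fa/\fp)\leq2(q-\dim\fa).$$
In particular, if $\f$ is a Killing foliation, then $3d\leq2q+b^1_B(\f)$.
\end{thmx}

For the foliation by points this is the inequality conjectured by F.~Galaz-Garc\'ia and C.~Searle \cite{GS}; see \cite{ES} for low dimensions and for isotropy-maximal actions. The foliated statement does not reduce to that case by deformation.

The proof starts from the fact that the orbits of $\fa$ are flat, so the Gauss equation restricts their second fundamental form. This idea is used for local symmetry rank bounds in \cite{Mou}. We combine it with a theorem of L.~Florit \cite{F} to find fields that are parallel on an open set, and we extend these fields with a soul construction.

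The bound improves by a factor of two when the fields have constant length.

\begin{thmx}\label{C}
In the setting of Theorem \ref{B}, suppose that every field in $\fa$ has constant length. Then
$$\dim(\fa/\fp)\leq\tfrac12(q-\dim\fa).$$
In particular, if a principal $\mathbb T^k$-bundle $P$ over a closed connected $m$-manifold has $b_1(P)=0$ and carries a connection metric with $\sec\geq0$, then $k\leq m/2$.
\end{thmx}

Both bounds are sharp (Example \ref{sharp}). They are the bounds that hold for effective and for almost free torus actions on rationally elliptic manifolds \cite[Theorem A]{GKR}, so they agree with the predictions of the Bott conjecture.

Our results fall short of those predictions in two respects. We do not prove the bound of Theorem \ref{C} for arbitrary almost free actions, and we do not classify the foliations of maximal defect.

\section{Preliminaries}

We refer to \cite{Mo} for Riemannian foliations. Throughout, $\f$ has codimension $q$, the manifold $M$ is connected, and a complete bundle-like metric is fixed. A \emph{geodesic} is a horizontal geodesic. It projects to a geodesic in each local quotient, and geodesics of local quotients lift. Inner products, the connection $\nabla$ and the curvature $R$ are the transverse ones, and local computations take place in local quotients. We write $K(u,v)=\ip{R(u,v)v}{u}$.

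\subsection{Basic cohomology}\label{basic}

For a saturated open set $U$, let $H(U)$ be the basic cohomology of $\f|_U$. By Cartan's formula, restriction maps are invariant under deformations along the flow of a foliate vector field.

By Molino's theory each leaf closure $J$ is a closed submanifold, on which the holonomy and the local flows of the Molino sheaf act transitively in the transverse directions. Hence $J$ has tubular neighborhoods of constant radius. Bump functions of the distance to leaf closures provide basic partitions of unity.

The homotheties of such a tube $U$ are foliate, so $H(U)$ is the basic cohomology of $\f|_J$. The leaves are dense in $J$, so a basic form on $J$ is determined by its value at one point. Therefore
\begin{equation}\label{tube}
\dim H(U)\leq2^q .
\end{equation}

\subsection{Commuting Killing fields}

A transverse Killing field $X$ satisfies $\nabla_v(\nabla X)=R(v,X)$, and it is determined by $X$ and $\nabla X$ at one point. If $X$ and $Y$ commute, then
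$$\nabla_XY=\nabla_YX=-\tfrac12\grad\ip XY .$$
Differentiating the first equality and using the Bianchi identity gives
\begin{equation}\label{comm}
R(X,Y)=[\nabla X,\nabla Y].
\end{equation}
With $\alpha(X,Y)=\nabla_XY$, this yields the Gauss equation
\begin{equation}\label{gauss}
K(X,Y)=|\alpha(X,Y)|^2-\ip{\alpha(X,X)}{\alpha(Y,Y)}.
\end{equation}

Let $\fa$ be an Abelian algebra of such fields. The values of $\alpha$ at $x$ are orthogonal to $\fa(x)$, because $\ip{\nabla_XY}Z$ is symmetric in $X,Y$ and skew in $X,Z$.

Evaluation $\fa\to\nu_x\f$ is injective on an open dense set. To see this, take a point $x$ near which its kernel has constant dimension, and extend an element $X$ of the kernel to a smooth section of the kernels. Differentiating shows that $\nabla X$ takes values in $\fa(x)$. It also vanishes on $\fa(x)$, since $\nabla_YX=\nabla_XY=0$ at $x$. A skew map with square zero vanishes, so $X=0$. We call $m=q-\dim\fa\geq0$ the \emph{cohomogeneity} of $\fa$.

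When $\sec_\f\geq0$ the Jacobi operators are positive semidefinite, so
\begin{equation}\label{zero}
K(u,v)=0\ \Rightarrow\ R(u,v)v=0,\qquad\quad K(u,\cdot)=0\ \Rightarrow\ R(u,\cdot)=0 .
\end{equation}
For the second implication, the first shows that $\ip{R(u,v)w}z$ is alternating in $v,w,z$. It then vanishes by the Bianchi identity.

\section{A bound for the basic Betti numbers}

In this section $\f$ is as in Theorem \ref{A}, and $Q=M/\overline\f$ has the quotient metric. We identify subsets of $Q$ with their preimages in $M$. For open sets $U\subset V$, let $b(U,V)$ be the rank of $H(V)\to H(U)$. The \emph{content} of a ball $B$ is $\cont(B)=b(B,5B)$.

\subsection{Critical points}

Given four nearby points $a,b,c,e$ of $Q$, we can lift them to a local quotient so that the distances from $a$ are preserved. The other distances do not decrease. Thus $Q$ satisfies the four-point comparison for curvature $\geq-1$ locally, and hence globally \cite{BGP}. It is a compact Alexandrov space of dimension at most $q$.

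Two minimizing geodesics that start at one point of $M$ project to a hinge in $Q$ whose angle is no larger. So Toponogov's hinge inequality holds with angles measured in $M$.

Let $p\in Q$ and $y\in M\setminus p$. Let $\Theta_y$ be the set of initial directions of the minimizing geodesics from $y$ to $p$. We call $y$ \emph{critical} for $p$ if $0\in\operatorname{conv}\Theta_y$. This depends only on the leaf closure of $y$.

\begin{lemma}\label{iso}
If no critical point for $p$ has distance from $p$ in $[r_1,r_2]$, where $r_1>0$, then a foliate flow moves $B(p,r_2)$ inside itself into $B(p,r_1)$.
\end{lemma}

\begin{proof}
For noncritical $y$, let $v_y$ be the shortest vector in $\operatorname{conv}\Theta_y$. Then $\ip{v_y}u>0$ for all $u\in\Theta_y$. The vector $v_y$ is canonical, so it is invariant under holonomy and under the local flows of the Molino sheaf. It therefore defines a smooth foliate section of $\nu\f$ along the leaf closure of $y$.

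Extend this section to a tube by parallel transport along normal geodesics. Since $\Theta$ is upper semicontinuous, the strict inequality persists on a saturated neighborhood. Patch finitely many of these fields with a basic partition of unity. The horizontal representative of the result is foliate and bounded, hence complete. By first variation, its flow decreases the distance to $p$ at a uniform rate on the closed annulus.
\end{proof}

\begin{lemma}\label{crit}
There is $N=N(q)$ such that, if $y_1,\dots,y_l$ are critical for $p$ and their distances $a_i$ from $p$ satisfy $2a_{i+1}\leq a_i\leq1$, then $l\leq N$.
\end{lemma}

\begin{proof}
Join one point of the leaf closure $p$ to the leaf closures of the $y_i$ by minimizing geodesics. For $i<j$, let $\theta$ be the angle between the $i$th and the $j$th, and let $c$ be the distance in $Q$ between their endpoints. Since $y_j$ is critical, the hinge inequalities at $y_j$ and at $p$ give
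\begin{align*}
\cosh a_i&\leq\cosh a_j\cosh c,\\
\cosh c&\leq\cosh a_i\cosh a_j-\sinh a_i\sinh a_j\cos\theta .
\end{align*}
Hence $\cos\theta\leq\tanh a_j/\tanh a_i\leq2/3$. The number of unit vectors in $\mathbb R^q$ with this property is bounded.
\end{proof}

\subsection{Coverings}

\begin{lemma}\label{cover}
Let $B_1,\dots,B_l$ be balls of the same radius and let $U^j=\bigcup_i10^jB_i$. Then
$$b(U^0,U^{q+1})\leq2^l(q+1)\max\{\cont(10^jB_i)\mid 1\leq i\leq l,\ 0\leq j\leq q\}.$$
\end{lemma}

\begin{proof}
For a nonempty set $\sigma$ of indices, put $B^j_\sigma=\bigcap_{i\in\sigma}10^jB_i$. Basic partitions of unity show that the \v Cech--de Rham complex of basic forms computes $H(U^j)$. So $H^n(U^j)$ has a natural filtration $F^0\supset\dots\supset F^{n+1}=0$, in which $F^s/F^{s+1}$ is a subquotient of $\bigoplus_{|\sigma|=s+1}H^{n-s}(B^j_\sigma)$.

Restrict classes from $U^{n+1}$ down to $U^0$ in $n+1$ steps. At step $s=0,\dots,n$, the classes lying in $F^s$ are sent into $F^{s+1}$ once we pass to a subspace. The codimension of that subspace is at most the rank of
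$$\bigoplus_{|\sigma|=s+1}H^{n-s}(B_\sigma^{n-s+1})\longrightarrow\bigoplus_{|\sigma|=s+1}H^{n-s}(B_\sigma^{n-s}).$$
Summing over $s$ and over $n\leq q$ gives
$$b(U^0,U^{q+1})\leq\sum_\sigma\sum_{j=0}^qb(B^j_\sigma,B^{j+1}_\sigma).$$
If $B^j_\sigma\neq\emptyset$ and $i\in\sigma$, then $B^j_\sigma\subset10^jB_i\subset5\cdot10^jB_i\subset B_\sigma^{j+1}$. Each term is therefore at most $\cont(10^jB_i)$.
\end{proof}

By volume comparison \cite{BGP}, a ball $B$ of radius $r\leq1/3$ is covered by a bounded number of balls of radius $10^{-q-3}r$ centered in $B$. Thus there is $\Lambda=\Lambda(q)\geq1$ such that
\begin{equation}\label{sub}
\cont(B)\leq\Lambda\cont(B')
\end{equation}
for some ball $B'$ with center in $B$ and radius at most $r/1000$.

\subsection{Proof of Theorem \ref{A}}

Say that $B=B(p,r)$ \emph{compresses} to $B'=B(p',r/2)$ if $p'\in2B$ and no critical point for $p'$ has distance from $p'$ in $[r/2,3r]$. In that case $B\subset B(p',3r)\subset5B$ and $5B'\subset5B$. By Lemma \ref{iso}, $B$ can be moved inside $5B$ into $B'$. Hence $\cont(B)\leq\cont(B')$.

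Suppose that $B$ admits an infinite sequence of compressions. The centers converge to a leaf closure at distance at most $4r$ from $p$. A thin tube $U\subset5B$ about it contains almost all balls of the sequence. So $H(5B)\to H(B)$ factors through $H(U)$, and $\cont(B)\leq2^q$ by \eqref{tube}. Consequently, a ball of larger content becomes incompressible after finitely many steps.

We claim that every ball of radius at most $1/3$ has content at most $2^q\Lambda^{N}$. Otherwise, alternate compressions with \eqref{sub}. This produces incompressible balls $B_0,\dots,B_N$ of radii $r_i$, with
$$r_{i+1}\leq r_i/1000,\qquad 5B_{i+1}\subset2B_i .$$
The center of $B_N$ lies in every $2B_i$. For each $i$ it therefore has a critical point at a distance in $[r_i/2,3r_i]$. This contradicts Lemma \ref{crit}.

Finally, cover $Q$ by balls of radius $10^{-q-1}$, their number being bounded in terms of $q$ and $D$. Lemma \ref{cover}, with $U^j=Q$ for all $j$, bounds $\dim H(Q)$. The last assertion follows by rescaling. \qed

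\section{Locally parallel Killing fields}

From now on $M$ is compact, $\sec_\f\geq0$, and $\fa$ is an Abelian algebra of transverse Killing fields of cohomogeneity $m$.

\subsection{Two algebraic lemmas}

The first lemma is due to Florit \cite{F} and rests on an argument of Otsuki. We include the proof.

\begin{lemma}[Florit]\label{florit}
Let $\alpha\colon V\times V\to W$ be a symmetric bilinear map into a Euclidean space, with $\ip{\alpha(X,X)}{\alpha(Y,Y)}\leq|\alpha(X,Y)|^2$ for all $X,Y$. Then $\{X\mid\alpha(X,\cdot)=0\}$ has codimension at most $2\dim W$.
\end{lemma}

\begin{proof}
Suppose $\alpha(X,X)=0$ and let $V_X=\ker\alpha(X,\cdot)$. Apply the hypothesis to $X+tZ$ and $Y\in V_X$, differentiate at $t=0$, and polarize. This gives
\begin{equation}\label{orth}
\alpha(X,V)\perp\alpha(V_X,V_X).
\end{equation}

We show by induction that $\alpha$ vanishes on a subspace $T$ with $\dim T\geq\dim V-\dim W$. If $\dim V>\dim W$, the complexified quadrics have a common zero $X+iY\neq0$. Then $\alpha(X,X)=\alpha(Y,Y)$ and $\alpha(X,Y)=0$, which forces $\alpha(X,X)=0$. We may assume $X\neq0$. By \eqref{orth}, $\alpha$ induces a map on $V_X/\mathbb RX$ with values in $\alpha(X,V)^\perp$. The difference of dimensions has dropped by one, and $T$ is the preimage of the subspace given by induction.

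Choose $Z\in V$ such that $\alpha(Z,\cdot)|_T$ has maximal rank, and let $X$ lie in its kernel. Maximality gives $\alpha(X,V)\subset\alpha(Z,T)$. These two spaces are orthogonal by \eqref{orth}, so $\alpha(X,\cdot)=0$. The kernel has dimension at least $\dim T-\dim W$.
\end{proof}

\begin{lemma}\label{pencil}
Let $\mathcal A\subset\mathfrak{so}(E)$ be a linear subspace such that
\begin{equation}\label{ineq}
|Aw+Bv|^2\geq4\ip{Av}{Bw}\qquad\text{for all }A,B\in\mathcal A,\ v,w\in E.
\end{equation}
Then $\dim\mathcal A\leq\frac12\dim E$.
\end{lemma}

\begin{proof}
If $Aw=0$, replace $v$ by $tv$ and let $t\to0$ from both sides. This gives $ABw=0$, so the kernel of each element of $\mathcal A$ is $\mathcal A$-invariant. Decompose $E$ orthogonally into minimal invariant subspaces. On each of them, every element of $\mathcal A$ is zero or invertible.

Work on one summand, where $A$ is invertible, and let $B\in\mathcal A$ and $C=A^{-1}B$. Suppose that $C$ has a nonreal eigenvalue. After subtracting a multiple of $A$ from $B$, there are $v\neq0$ and $\mu>0$ with $C^2v=-\mu v$. For $w=-Cv$ we get $Aw+Bv=0$ and $Bw=\mu Av$, which contradicts \eqref{ineq}.

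So $C$ has a real eigenvalue $\lambda$, and $B=\lambda A$ on the summand. Each summand thus contributes at most one to $\dim\mathcal A$, and it has dimension at least two if it contributes.
\end{proof}

\subsection{The generic rank}

\begin{lemma}\label{second}
Let $\Delta\subset\fa$ be a subspace such that $\alpha(X,Y)$ and $\Hess\ip XY$ vanish at $x$ for all $X,Y\in\Delta$. Then, at $x$, we have $K(X,v)=|\nabla_vX|^2$ for $X\in\Delta$, and $\{\nabla X\mid X\in\Delta\}$ satisfies \eqref{ineq}.
\end{lemma}

\begin{proof}
Put $A=\nabla X$, $B=\nabla Y$, $P=\ip{R(v,Y)w}X$ and $P'=\ip{R(v,X)w}Y$. The vanishing of the Hessian says that
$$P'+P=-\ip{Av}{Bw}-\ip{Aw}{Bv}.$$
The Bianchi identity and \eqref{comm} give
$$P'-P=\ip{R(X,Y)v}w=\ip{Av}{Bw}-\ip{Aw}{Bv}.$$
Hence $P=-\ip{Av}{Bw}$, which includes the first claim.

By \eqref{gauss}, the nonnegative function $t\mapsto K(X+tv,Y+tw)$ vanishes at $0$. Its coefficient of $t^2$ is therefore nonnegative, and this coefficient is
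$$K(v,Y)+K(X,w)+2\ip{R(X,Y)w}v+2P=|Aw+Bv|^2-4\ip{Av}{Bw}.\qedhere$$
\end{proof}

\begin{proposition}\label{local}
Some subspace of $\fa$ of codimension at most $2m$ is parallel on a nonempty open set.
\end{proposition}

\begin{proof}
Consider
$$\Delta_x=\{X\mid\alpha_x(X,\fa)=0\},\qquad\fb_x=\{X\mid(\nabla X)_x=0\}\subset\Delta_x .$$
Take a connected open set on which evaluation is injective and both spaces have constant dimension, and let $x$ lie in it. Let $W$ be the span of $\alpha_x(\fa,\fa)$ and let $E=(\fa(x)\oplus W)^\perp$, so that $\dim W+\dim E=m$. By \eqref{gauss} and Lemma \ref{florit}, $\codim\Delta_x\leq2\dim W$.

Extend $X\in\Delta_x$ to a smooth section $y\mapsto X^y\in\Delta_y$, and fix $Y\in\Delta_x$. The differential of the function $\ip{X^y}Y$ vanishes at the point $y$. Differentiate this identity in $y$ at $x$. The term containing the derivative of the section vanishes because $Y\in\Delta_x$. What remains is $\Hess\ip XY=0$ at $x$, so Lemma \ref{second} applies to $\Delta_x$.

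For $X\in\Delta_x$ and any $Y\in\fa$ we have $K(X,Y)=0$. By \eqref{zero} and \eqref{comm},
$$0=R(X,Y)Y=\nabla_{\alpha(Y,Y)}X .$$
Thus $\nabla X$ vanishes on $\fa(x)\oplus W$, and it lies in $\mathfrak{so}(E)$. Lemma \ref{pencil} gives
$$\codim\fb_x\leq2\dim W+\tfrac12\dim E\leq2m .$$

It remains to see that $\fb_x$ does not depend on $x$. If $X\in\fb_x$, then $K(X,\cdot)=0$ at $x$ by Lemma \ref{second}. So $\nabla_v(\nabla X)=R(v,X)=0$ at $x$, by \eqref{zero}. For a smooth section $X^y\in\fb_y$, differentiating $(\nabla X^y)_y=0$ now shows that the derivative of the section lies in $\fb_y$. Hence $\fb_y$ is constant.
\end{proof}

\section{Extending parallel fields}

For a subspace $\fb\subset\fa$, let $Z(\fb)$ be the closed saturated set on which $\nabla X=0$ for all $X\in\fb$. A compact connected saturated set is called \emph{convex} if it contains every sufficiently short geodesic whose endpoints lie in it.

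Choose $\kappa\geq\sec_\f$ and $t_0>0$ with $\kappa t_0^2\leq1$. We take $t_0$ so small that every ball of radius $10t_0$ lies in a simple open set and projects to a strongly convex ball.

\subsection{Convexity}

The next lemma is a form of Berger's comparison theorem.

\begin{lemma}\label{berger}
Let $X\in\fa$ satisfy $\nabla X=0$ at $z$, and let $\gamma$ be a unit speed geodesic from $z$. Then $(|X|^2)'\leq0$ along $\gamma$ on $[0,t_0]$. If equality holds at $t$, then $X$ is parallel along $\gamma|_{[0,t]}$.

Moreover, if $|X|$ has a local minimum at $z$, then $\nabla X=0$ near $z$.
\end{lemma}

\begin{proof}
Along $\gamma$ we have $X''=-\mathcal RX$ with $0\leq\mathcal R\leq\kappa$, and $X'(0)=0$. Put $I=\int_0^t\ip{\mathcal RX}X$. Since $|\mathcal RX|^2\leq\kappa\ip{\mathcal RX}X$, we get $|X'(s)|^2\leq\kappa sI$ for $s\leq t$. Hence
$$\ip X{X'}(t)=\int_0^t|X'|^2-I\leq-I/2,$$
which proves the first two claims.

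At a local minimum, $X$ is then parallel along all short geodesics from $z$. So the closed form $dX^\flat$ is annihilated by the radial field. It is therefore invariant under the dilations of normal coordinates, and it vanishes.
\end{proof}

\begin{lemma}\label{convex}
Let $L$ be a connected component of $Z(\fb)$ with nonempty interior. Then $L$ is convex. Moreover, let $y$ be an interior point of $L$, and let $z$ be joined to $y$ by a geodesic of length less than $t_0$. If $|X|(z)=|X|(y)$ for all $X\in\fb$, then $z\in Z(\fb)$.
\end{lemma}

\begin{proof}
For the second claim, work in a local quotient and assume $z\neq y$. By Lemma \ref{berger}, $X$ is parallel along the geodesics to $z$ from all points near $y$. Thus $\nabla_vX=0$ for an open set of vectors $v$ at $z$, and $\nabla X=0$ at $z$.

By Lemma \ref{berger} again, each $|X|$ is constant along short geodesics between points of $L$, hence constant on $L$. If $z\in L$ is within $t_0/2$ of an interior point $y$, the second claim shows that $L$ contains the cone from $z$ over a neighborhood of $y$. So the closure of the interior is open in $L$, and it equals $L$. Applying the second claim once more, every geodesic of length less than $t_0/2$ with endpoints in $L$ lies in $L$.
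\end{proof}

\begin{lemma}\label{boundary}
Let $L\neq M$ be as in Lemma \ref{convex}. There is a subspace $\fb'\subset\fb$ of codimension at most one such that the component of $Z(\fb')$ containing $L$ is strictly larger than $L$.
\end{lemma}

\begin{proof}
Take an interior point $w$ very close to $\partial L$, and a nearest point $z\in\partial L$. In a local quotient, the ball about $w$ through $z$ lies in $L$. Extend the geodesic from $w$ slightly beyond $z$ to a point $y$, and let $n$ be its velocity there. Then $y\notin L$, since otherwise $z$ would be interior by convexity.

Fix $\lambda$ with $\lambda^2>2q$. Suppose $y$ is close enough to $z$. Then, for every unit vector $e\perp n$, the geodesics arriving at $y$ in the directions $n\pm\lambda e$ come from the ball. Let $\beta(X,Y)=-n\ip XY$ be the negative of the derivative at $y$ in the direction $n$. Lemma \ref{berger} gives
$$\big|e(|X|^2)\big|\leq\beta(X,X)/\lambda\qquad\text{for all }X\in\fb .$$
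In particular $\beta$ is positive semidefinite on $\fb$. If $X,Y\in\fb$ were $\beta$-orthonormal, \eqref{gauss} would give
$$4K(X,Y)=|\grad\ip XY|^2-\ip{\grad|X|^2}{\grad|Y|^2}\leq-1+\frac{2(q-1)}{\lambda^2}<0 .$$
So $\fb'=\ker\beta$ has codimension at most one.

By Lemma \ref{berger}, the fields of $\fb'$ are parallel along the geodesic from $w$ to $y$. By Lemma \ref{convex}, that geodesic lies in $Z(\fb')$.
\end{proof}

\subsection{A transverse soul}

We adapt the constructions of Cheeger--Gromoll \cite{CG} and Sharafutdinov \cite{S}. The \emph{transverse length} of a curve is the length of its projections to local quotients.

\begin{lemma}\label{soul}
Let $L\neq M$ be convex, with nonempty interior, and invariant under the flows of $\fa$. Then the interior of $L$ contains a closed, connected, saturated, $\fa$-invariant submanifold $S$ of positive codimension which is totally geodesic in local quotients. For each $\varepsilon>0$ there is a continuous retraction $L\to S$ that increases transverse lengths by a factor of at most $1+\varepsilon$.
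\end{lemma}

\begin{proof}
By the local structure theorem \cite[Theorem 1.6]{CG}, a convex set $C$ is a topological manifold with boundary whose interior is transversely totally geodesic. Suppose $\partial C\neq\emptyset$, and let $\rho$ be the distance to $\partial C$ within $C$.

The function $\rho$ is basic and $\fa$-invariant. It is concave along geodesics in $C$, by \cite[Theorem 1.10]{CG}. The proof of that theorem uses only curves close to one shortest geodesic to $\partial C$. It therefore applies in a chain of local quotients along that geodesic.

Let $a=\max\rho$ and $C_s=\{\rho\geq s\}$. Any point of $C$ is joined to any leaf closure in $C$ by a shortest horizontal curve in $C$, and this curve is a geodesic. So each $C_s$ is connected and convex. The set $C_a$ has smaller dimension than $C$. Starting from $L$ and iterating, we reach a set $S$ without boundary.

It suffices to retract $C$ onto $C_a$. At distance at most $h$ from a convex set, with $h$ small, nearest point projection is continuous and foliate. In local quotients it is locally $(1+ch^2)$-Lipschitz, where $c$ depends only on $\kappa$. This follows from the first and second variation of the distance between the two projecting geodesics.

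Let $D$ bound the distance to $C_a$ within $C$. By concavity, $C_s$ lies within $D\delta/(a-s)$ of $C_{s+\delta}$. For $\eta>0$, project from $C$ to $C_{a-\eta}$ in equal steps $\delta$. The product of the Lipschitz constants tends to $1$ as $\delta\to0$. The final projection $C_{a-\eta}\to C_a$ has a Lipschitz constant that tends to $1$ as $\eta\to0$.
\end{proof}

\begin{lemma}\label{flat}
In the setting of Lemma \ref{soul}, let $X\in\fa$ restrict to a parallel field of $\f|_S$. Then $R(X,\cdot)=0$ along $S$. If $\nabla X=0$ at one point of $S$, then $\nabla X=0$ on $L$.
\end{lemma}

\begin{proof}
If $X|_S=0$, the first claim is trivial and the second holds because then $X=0$. So assume $|X|=1$ on $S$. Then $\xi=X^\flat|_S$ is a closed basic form of norm one.

Let $\gamma$ be a curve in $S$, and let $\sigma$ be homotopic to $\gamma$ in $L$ with fixed endpoints. Applying the retractions of Lemma \ref{soul} to the homotopy gives
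\begin{equation}\label{calib}
\int_\gamma\xi\leq\text{transverse length of }\sigma .
\end{equation}

Join $x\in S$ to $y\in L$ by a curve in $L$ of transverse length $\ell$, and move this curve by the flow of $X$ for time $T$. Then \eqref{calib} yields $T\leq T|X|(y)+2\ell$. Letting $T\to\infty$, we get $|X|\geq1$ on $L$.

Next let $\gamma\colon[0,T]\to S$ be a geodesic tangent to $X$. Along it, $\ric(X,X)$ is a constant $a\geq0$, and the directions tangent to $S$ contribute nothing to it. So some parallel unit normal field $\nu$ satisfies $\int K(X,\nu)\geq aT/q$. Let $\sigma$ be the curve $\exp(s\nu)$, joined to the endpoints of $\gamma$ by normal segments. For small $s$ it lies in $L$. Second variation and \eqref{calib} give
$$T\leq T\Big(1-\frac{as^2}{2q}+cs^3\Big)+2s,$$
with $c$ independent of $T$. Taking $s$ small and then $T$ large shows that $a=0$. By \eqref{zero}, $R(X,\cdot)=0$ along $S$.

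Finally, consider the set of interior points of $L$ at which $\nabla X=0$ and $|X|=1$. It is closed in the interior. It is also open, by Lemma \ref{berger}, because $|X|\geq1$ on $L$. The interior of $L$ is connected and dense in $L$, so the last claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

We argue by induction on $q$, the case $q=0$ being trivial. Let $\mathcal L$ be the family of those components $L\neq M$ of sets $Z(\fb)$ that have nonempty interior. Each $L\in\mathcal L$ is convex and $\fa$-invariant. Let $\fb_L$ be the space of all fields in $\fa$ that are parallel on $L$. Then $L$ is a component of $Z(\fb_L)$. We claim that
\begin{equation}\label{key}
\codim\fb_L\leq2m-1 .
\end{equation}

Let $S\subset L$ be given by Lemma \ref{soul}, let $e\geq1$ be its codimension, and fix $x\in S$. Let $r$ be the dimension of the space of fields in $\fa$ that vanish on $S$. The cohomogeneity of $\fa|_S$ is $m-e+r$. By induction, the space $\fb$ of fields whose restriction to $S$ is parallel has codimension at most $2(m-e+r)$.

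For $X\in\fb$, the operator $(\nabla X)_x$ is a skew endomorphism of the normal space of $S$. These endomorphisms commute, by Lemma \ref{flat} and \eqref{comm}. So they span a space of dimension at most $e/2$. The map $X\mapsto(\nabla X)_x$ is injective on the fields that vanish on $S$, so $r\leq e/2$. By Lemma \ref{flat}, its kernel on $\fb$ lies in $\fb_L$. Hence
$$\codim\fb_L\leq2(m-e+r)+\frac e2\leq2m-\frac e2,$$
which proves \eqref{key}.

If $\mathcal L$ is empty, the subspace given by Proposition \ref{local} is parallel on all of $M$, and we are done. Otherwise choose $L\in\mathcal L$ with $\dim\fb_L$ minimal. Lemma \ref{boundary} gives a subspace $\fb'\subset\fb_L$ of codimension at most one and a component $L'\supsetneq L$ of $Z(\fb')$. Not all of $\fb_L$ is parallel on $L'$, so minimality forces $L'=M$. Thus $\fb'\subset\fp$, and $\codim\fp\leq2m$ by \eqref{key}.

The form dual to a nonzero parallel field is closed, basic and nowhere zero. As $M$ is compact it is not exact, so $\dim\fp\leq b^1_B(\f)$. For a Killing foliation, take $\fa$ to be the structural algebra. Then $d-b^1_B(\f)\leq2(q-d)$. \qed

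\subsection{Proof of Theorem \ref{C}}

All functions $\ip XY$ are constant. So evaluation is injective everywhere, $\alpha=0$, and Lemma \ref{second} applies to $\Delta=\fa$ at any point $x$. The operators $(\nabla X)_x$ vanish on $\fa(x)$ and act on its $m$-dimensional orthogonal complement.

By Lemma \ref{pencil}, the fields with $(\nabla X)_x=0$ form a subspace of codimension at most $m/2$. For such a field the zero set of $\nabla X$ is closed. It is open by Lemma \ref{berger}, since $|X|$ is constant. Hence $X\in\fp$.

For the last assertion, apply this to the foliation of $P$ by points and the fundamental fields of the action. Here $\fp=0$ because $b_1(P)=0$. \qed

\begin{example}\label{sharp}
Let $\mathbb T^{2j}$ act linearly on $N=(\mathbb S^3)^j$. For $h\in\{1,2\}$ and $j\geq2$, choose a dense subgroup $\mathbb R^h\subset\mathbb T^{2j}$ that acts locally freely. Its orbits form a nonnegatively curved Killing foliation with $b^1_B=0$, codimension $q=3j-h$ and defect $2j-h=\lfloor2q/3\rfloor$.

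The suspension of a topological generator of $\mathbb T^{2j}$ has $b^1_B=0$, codimension $3j$ and defect $2j$. So Theorem \ref{B} is sharp in every residue class modulo three.

The product of the Hopf bundles $(\mathbb S^3)^j\to(\mathbb S^2)^j$ gives equality in Theorem \ref{C}.
\end{example}

\end{document}
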